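# Algebraicity from reduction modulo $p$: the conjectures of Ruzsa and van der Poorten

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ruzsa's conjecture of 1971: a congruence-preserving integer sequence with $\limsup |a(n)|^{1/n}<e$ is a polynomial. We also prove van der Poorten's conjecture that the reductions modulo $p$ of a transcendental diagonal have unbounded algebraic degree. In fact the degree is at least $cp$ for all large $p$, which is optimal up to the constant. Both results follow from a general theorem: a $G$-function whose reductions are rational or algebraic of small complexity is itself rational or algebraic.

## 1. Introduction

### 1.1. Maps that commute with reduction

Khare and Prasad [KP] asked when a map compatible with reduction modulo almost all primes must be algebraic. For homomorphisms of Mordell–Weil groups the heart of the question is the support problem, solved by Larsen [La]. In their last section they turn to arbitrary maps of rational varieties, and observe that the answer is negative for the affine line over $\mathbb Z$. A conjecture of Ruzsa predicts exactly how fast a counterexample must grow.

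**Conjecture** (Ruzsa [Ru]). *Let $a:\mathbb N\to\mathbb Z$ satisfy $a(n+k)\equiv a(n)\pmod k$ for all $n\ge0$ and $k\ge1$. If $\limsup|a(n)|^{1/n}<e$, then $a$ is a polynomial.*

Hall [Ha] and Ruzsa [Ru] proved this with $e-1$ in place of $e$. Perelli and Zannier [PZ] reached $e^{0.66}$. They also showed that, under the hypothesis of the conjecture, $\sum a(n)x^n$ satisfies a linear differential equation. The best previous bound is Zannier's $e^{0.75}$, from 1996 [Za]. Recently Delaygue [Dy] treated series with at most two singular directions.

We prove the conjecture, using only congruences modulo primes.

**Theorem 1.** *Let $(I,\kappa)$ be $(\mathbb N,1)$ or $(\mathbb Z,2)$. Let $\mathcal P$ be a set of primes with*
$$\delta:=\liminf_{X\to\infty}\frac1X\sum_{p\in\mathcal P,\ p\le X}\log p>0.$$
*Let $a:I\to\mathbb Z$ satisfy $a(n+p)\equiv a(n)\pmod p$ for all $n\in I$ and $p\in\mathcal P$. If*
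$$\limsup_{|n|\to\infty}|a(n)|^{1/|n|}<e^{\kappa\delta},$$
*then $a$ is a polynomial with rational coefficients.*

The case $I=\mathbb N$, $\delta=1$ contains Ruzsa's conjecture. The case $I=\mathbb Z$, $\delta=1$ is the setting of Khare and Prasad, where the threshold is $e^2$.

Both thresholds are sharp, by the construction in [Ha]. Enumerate $I$ as $n_0,n_1,\dots$, in the order $0,1,2,\dots$ or $0,1,-1,2,-2,\dots$. Given the earlier values, the congruences prescribe one class for $a(n_s)$ modulo $\Pi_s=\prod_{p\le s}p$. This leaves two choices in $[0,2\Pi_s)$. So uncountably many maps commute with reduction modulo every prime and satisfy $|a(n)|\le e^{(\kappa+o(1))|n|}$.

### 1.2. Diagonals

Let $K$ be a number field. Throughout, $p$ denotes the residue characteristic of a prime $\mathfrak p$ of $K$. If the coefficients of $f\in K[[x]]$ are integral at $\mathfrak p$, we write $f_{\mathfrak p}$ for its reduction.

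The *diagonal* of $\sum c_{i_1,\dots,i_m}x_1^{i_1}\cdots x_m^{i_m}$ is $\sum c_{n,\dots,n}x^n$. If $f$ is the diagonal of an algebraic power series, then $f_{\mathfrak p}$ is algebraic for almost all $\mathfrak p$, by Furstenberg [Fu] and Deligne [De]. Let $d_{\mathfrak p}$ be its degree. Upper bounds $d_{\mathfrak p}\le p^{O(1)}$ are due to Adamczewski and Bell [AB], and were sharpened in [ABC].

Van der Poorten [vdP] conjectured that $d_{\mathfrak p}$ is unbounded when $f$ is transcendental. To our knowledge, lower bounds were available only for special classes of series, such as those satisfying Lucas congruences (see [AB]). Even the assertion that $f$ is rational when almost all $f_{\mathfrak p}$ are rational is recorded as a conjecture in [DR].

**Theorem 2.** *Let $f$ be the diagonal of an algebraic power series over $K$. If $f$ is not rational, then $f_{\mathfrak p}$ is rational for only finitely many $\mathfrak p$. If $f$ is transcendental, there is $c>0$ such that $d_{\mathfrak p}>cp$ for all but finitely many $\mathfrak p$.*

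The order of magnitude is optimal. For the transcendental diagonal $f=\sum\binom{2n}n^2x^n$, Lucas's theorem shows that $f_p^{\,p-1}$ is rational, so $d_p\le p-1$.

### 1.3. The general theorem

A series $f=\sum f_nx^n\in K[[x]]$ is a *$G$-function* if it satisfies a linear differential equation over $K(x)$, and the conjugates of $f_n$ and the common denominator of $f_0,\dots,f_n$ grow at most exponentially.

For $f\ne0$, let $L$ be the monic differential operator of least order annihilating $f$. We say $L$ is *solvable at $\mathfrak p$* if its generic $\mathfrak p$-adic radius of convergence is at least $1$ (see §2). Call a set $S$ of primes *thin* if $\sum_{\mathfrak p\in S}(\log p)/p<\infty$.

**Theorem 3.** *Let $f\ne0$ be a $G$-function. There are a constant $c>0$, a thin set $S$ and a finite set $S_0$ such that the following holds for every $\mathfrak p$ at which $f$ is integral.*

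*(a) Suppose $f$ is not rational. If $\mathfrak p\notin S$, then $f_{\mathfrak p}$ is not a rational function of degree at most $cp^2$. If $\mathfrak p\notin S_0$ and $L$ is solvable at $\mathfrak p$, then $f_{\mathfrak p}$ is not rational.*

*(b) Suppose $f$ is transcendental. If $\mathfrak p\notin S$, then $f_{\mathfrak p}$ is not a root of any nonzero polynomial $Q(x,Y)$ with $\deg_YQ\le cp$ and $\deg_xQ\le cp^2$. If $\mathfrak p\notin S_0$ and $L$ is solvable at $\mathfrak p$, then $f_{\mathfrak p}$ is not algebraic of degree at most $cp$.*

A differential equation alone does not suffice. The series $\sum n!\,x^n$ satisfies one, and it reduces modulo every $p$ to a polynomial of degree less than $p$.

### 1.4. The method

The order of vanishing of a solution of $L$ in characteristic $p$ is congruent modulo $p$ to a local exponent. This classical fact says little about functions of degree about $p$.

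We also use the divided derivative $\frac1{p!}(d/dx)^p$, which preserves integral power series. For most $p$, the module it generates from $f$, together with $d/dx$, is a lattice. We show that the least order of vanishing on the regular part of this lattice is congruent to an exponent modulo $p^2$. A determinant estimate shows that this least order differs from the order of $f_{\mathfrak p}$ by $O(p)$. The exponents are fixed rational numbers, so the congruence becomes an equality. Hence the poles of $f_{\mathfrak p}$ are bounded independently of $\mathfrak p$.

The use of $G$-function theory in Ruzsa's problem goes back to Zannier [Za]. Our lattices are inspired by Christol's Frobenius antecedents and Berthelot's differential operators of finite level [Be], although neither theory is needed. The determinant estimate is in the spirit of Shidlovsky's lemma.

## 2. Results used

Put $\partial=d/dx$ and $\partial^{[n]}=\partial^n/n!$. Let $r$ be the order of $L$, and write
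$$\partial^{[n]}f=\sum_{i<r}g_{n,i}\,\partial^if,\qquad g_{n,i}\in K(x).$$
Let $v_{\mathfrak p}$ be the Gauss valuation on $K(x)$, normalized by $v_{\mathfrak p}(p)=1$. For $N\ge1$ put
$$s_{\mathfrak p}(N)=\max_{n<N,\ i<r}\bigl(-v_{\mathfrak p}(g_{n,i})\bigr)\ \ge 0 .$$
Solvability at $\mathfrak p$ means $s_{\mathfrak p}(N)=o(N)$.

We quote three results. Theorems 1 and 3(a) use only the first.

**(A)** *If $f\neq0$ is a $G$-function, then $\sum_{\mathfrak p}s_{\mathfrak p}(N)\log p=O(N)$. Moreover, all singularities of $L$ on $\mathbb P^1$ are regular, with rational exponents.*

The estimate is Galochkin's condition, which holds by the theorem of D. and G. Chudnovsky [CC]. The second assertion follows from it by results of Bombieri, André and Katz. See [An, Chapters IV, VI] or [DGS, Chapters III, VII, VIII].

**(B)** *A nonzero diagonal of an algebraic power series over $K$ is a $G$-function. For almost all $\mathfrak p$, it is integral at $\mathfrak p$ and its minimal operator is solvable at $\mathfrak p$.*

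Indeed, it is the diagonal of a rational function [DL], so $L$ is a right factor of a Picard–Fuchs operator [Ch]. Picard–Fuchs operators have a Frobenius structure, and are therefore solvable, at almost all primes. See [An, Chapter V, Appendix] and [Ke, Theorem 22.2.1]. Solvability passes to right factors.

**(C)** *Let $\omega$ be a rational $1$-form on a curve over a number field. If $d-\omega$ has zero $p$-curvature at all primes outside a thin set, then a positive integer multiple of $\omega$ is the logarithmic differential of a rational function.*

This is the rank one case of Grothendieck's conjecture, due to the Chudnovskys and André, in its density-one form. It follows from Bost's theorem on algebraic Lie subalgebras as in [Bo, §2.4]. One writes $\omega$ as the pullback of an invariant form on a generalized Jacobian $\mathcal J$, and applies that theorem to the graph of this form in $\operatorname{Lie}(\mathcal J\times\mathbb G_m)$. The density-one version of Bost's theorem is in [Ta, §2.3], based on work of Gasbarri and Herblot.

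Theorem 2 follows at once from Theorem 3 and (B).

## 3. Lattices stable under divided derivatives

Fix a $G$-function $f\ne0$. Let $\Sigma$ consist of $0$ and the finite singularities of $L$. Theorem 3 over a finite extension of $K$ implies Theorem 3 over $K$, so we assume $\Sigma\subset K$. Put
$$\ell=|\Sigma|,\qquad q=\prod_{\beta\in\Sigma}(x-\beta).$$

At an ordinary point the exponents are $0,\dots,r-1$. By (A), there are positive integers $A,D$ such that every exponent $\lambda$, at every point of $\mathbb P^1$, satisfies $|\lambda|\le A$ and $D\lambda\in\mathbb Z$. Put
$$B=A(\ell+1),\qquad C=r^3\ell,\qquad c_1=\frac1{D(A+C+2)},\qquad c=\frac{c_1}B .$$

Call $\mathfrak p$ *good* if it is unramified over $\mathbb Q$, if $p>\max(r,D)$, and if the elements of $\Sigma$ are integral at $\mathfrak p$ and distinct modulo $\mathfrak p$. Almost all primes are good.

Fix a good prime. Let $E$ be the maximal unramified extension of $K_{\mathfrak p}$, let $W$ be its ring of integers, and let $F=W/pW=\overline{\mathbb F}_p$. The ring $\mathcal O=W[x]_{(p)}$ is a discrete valuation ring with uniformizer $p$ and residue field $F(x)$. It is stable under all $\partial^{[n]}$. A bar denotes reduction modulo $p$.

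The series $f,\dots,\partial^{r-1}f$ remain linearly independent over $E(x)$. Put
$$M=\bigoplus_{i<r}E(x)\,\partial^if,\qquad \Lambda(N)=\sum_{n<N}\mathcal O\,\partial^{[n]}f\subset M\quad(0\le N\le\infty).$$
The identities
$$\partial^{[n]}(uh)=\sum_{i=0}^n\partial^{[i]}u\;\partial^{[n-i]}h,\qquad \partial^{[i]}\partial^{[n]}=\binom{i+n}{i}\partial^{[i+n]}\tag{1}$$
give
$$\partial^{[n]}\Lambda(N)\subset\Lambda(N+n).\tag{2}$$

For $k\ge1$, let $\Lambda_k\subset\Lambda(\infty)$ be the smallest $\mathcal O$-module that contains $f$ and is stable under $\partial^{[n]}$ for all $n\le p^k$.

This module is stable under $\partial^{[n]}$ for all $n<p^{k+1}$. Indeed, if $n=\sum_{i\le k}n_ip^i$ in base $p$, Legendre's formula shows that $\prod_i(\partial^{[p^i]})^{n_i}$ is a $p$-adic unit times $\partial^{[n]}$.

We call $\mathfrak p$ *$k$-bounded* if $\Lambda_k$ is finitely generated over $\mathcal O$. In that case $\Lambda_k$ is free of rank $r$.

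**Lemma 4.** *The good primes that are not $1$-bounded form a thin set. A good prime at which $L$ is solvable is $k$-bounded for every $k$.*

*Proof.* Suppose $\Lambda(jp^k)=\Lambda((j+1)p^k)$ for some $j\ge1$. By (2), this finitely generated module is stable under $\partial^{[n]}$ for $n\le p^k$, so it contains $\Lambda_k$.

Therefore, if $\mathfrak p$ is not $k$-bounded, the chain $\Lambda(p^k)\subset\Lambda(2p^k)\subset\cdots$ is strictly increasing. Since $p>r$, we have $\Lambda(r)=\bigoplus_{i<r}\mathcal O\,\partial^if\subset\Lambda(p^k)$. Also $\Lambda(N)\subset p^{-s_{\mathfrak p}(N)}\Lambda(r)$. Comparing lengths gives
$$r\,s_{\mathfrak p}(N)\ge N/p^k-2\qquad(N\ge1).$$
This is incompatible with solvability, which proves the second assertion.

Now take $k=1$, multiply by $(\log p)/N$, and sum over any finite set of good primes that are not $1$-bounded. Let $N\to\infty$. By (A), the sum $\sum(\log p)/p$ is bounded independently of the finite set. ∎

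**Lemma 5.** *If $\mathfrak p$ is $k$-bounded, then $\Lambda_k=\Lambda(rp^k)$.*

*Proof.* Since $r+1\le p$, we have $\Lambda(jp^k)\subset\Lambda_k$ for $0\le j\le r+1$. Let $U_j$ be the image of $\Lambda(jp^k)$ in the $r$-dimensional $F(x)$-vector space $\Lambda_k/p\Lambda_k$. Then $U_j=U_{j+1}$ for some $j\le r$.

The preimage of $U_j$ in $\Lambda_k$ contains $f$, because $U_{j+1}\supset U_1$. By (2), it is stable under $\partial^{[n]}$ for $n\le p^k$. So it is all of $\Lambda_k$. Nakayama's lemma finishes the proof. ∎

## 4. Orders of vanishing in characteristic $p$

For each point $\bar\alpha\in\mathbb P^1(F)$ choose a lift $\alpha\in W\cup\{\infty\}$, taking $\alpha\in\Sigma$ whenever possible. Put $t=x-\alpha$, or $t=1/x$ if $\alpha=\infty$. In both cases $\mathcal O=W[t]_{(p)}$. Put
$$\theta=t\frac d{dt},\qquad T_n=\binom\theta n .$$
For finite $\alpha$ we have $T_n=t^n\partial^{[n]}$. For $\alpha=\infty$, the operator $T_n$ is $(-1)^nx^n\partial^{[n]}$ plus an integral combination of the $x^j\partial^{[j]}$ with $j<n$. In both cases, the $T_nf$ with $n<N$ generate $\Lambda(N)$.

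Let $b$ be a positive integer prime to $p$. The divided derivatives of $F(x)$ extend termwise to $F((t^{1/b}))$ by the usual binomial formulas. These make sense because $\binom\nu n\in\mathbb Z_{(p)}$ for $\nu\in\mathbb Z_{(p)}$. The identities (1) still hold, and
$$T_n\,t^\nu=\binom\nu n t^\nu.\tag{3}$$
We normalize the order by $\operatorname{ord}t=1$.

**Definition.** An element $y\in F((t^{1/b}))$ is a *residual solution* if every finite relation $\sum u_n\partial^{[n]}f=0$ with $u_n\in\mathcal O$ implies $\sum\bar u_n\partial^{[n]}y=0$.

Residual solutions form an $F$-vector space. The following proposition is the core of the paper.

**Proposition 6.** *Let $\mathfrak p$ be good and $k$-bounded. Let $y\in F((t^{1/b}))$ be a nonzero residual solution of order $\mu$. Suppose that*
$$b\le c_1p\qquad\text{and}\qquad b|\mu|\le c_1p^{k+1}.$$
*Then $\mu-\lambda$ is a nonnegative integer for some exponent $\lambda$ of $L$ at $\alpha$.*

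*Proof.* The decomposition $F((t^{1/b}))=\bigoplus_{0\le j<b}t^{j/b}F((t))$ is preserved by $F(x)$ and by all $\partial^{[n]}$. Replacing $y$ by one component, we may assume $y\in t^\mu F[[t]]$.

Since $y$ is a residual solution, the map
$$\varphi:\Lambda(\infty)\to t^\mu F((t)),\qquad \sum u_n\partial^{[n]}f\mapsto\sum\bar u_n\partial^{[n]}y$$
is well defined. It satisfies $\varphi(uh)=\bar u\,\varphi(h)$ for $u\in\mathcal O$. By (1), it commutes with all $\partial^{[n]}$, and hence with all $T_n$.

*Step 1: a local lattice.* Since $L$ is Fuchsian,
$$L=\partial^r+\sum_{i=1}^r\frac{P_i}{q^i}\,\partial^{r-i},\qquad P_i\in K[x],\quad\deg P_i\le i(\ell-1).$$
Put $w=\prod_{\beta\in\Sigma\setminus\{\alpha\}}(x-\beta)^r$ for finite $\alpha$, and $w=\prod_{\beta\in\Sigma}(1-\beta t)^r$ for $\alpha=\infty$. Then $w\in W[t]$, and its value at $t=0$ is a unit of $W$. The equation $Lf=0$ takes the form
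$$w\,\theta^rf+w_1\theta^{r-1}f+\dots+w_rf=0,\tag{4}$$
where $w,w_1,\dots,w_r\in E[t]$ have degree at most $r\ell$. The indicial polynomial at $\alpha$ is
$$\chi(X)=X^r+\sum_{i=1}^r\frac{w_i(0)}{w(0)}X^{r-i}=\prod_{i=1}^r(X-\lambda_i).$$

Let $R=W[t]_{(p,t)}$. Then $w\in R^\times$ and $R/pR=F[t]_{(t)}$. Since $pR$ is prime and $\mathcal O=R_{(p)}$, we have $\mathcal O\cap R[1/p]=R$. Put
$$\mathcal M=\bigoplus_{i<r}R[1/p]\,\theta^if,\qquad \Gamma=\Lambda_k\cap\mathcal M.$$
Note that $f\in\Gamma$. By (4), both $\mathcal M$ and $t\mathcal M$ are stable under $\theta$. On $\mathcal M/t\mathcal M\cong E^r$, the operator $\theta$ has characteristic polynomial $\chi$. Hence
$$\chi(\theta)\mathcal M\subset t\mathcal M.\tag{5}$$

*Step 2: orders on $\Gamma$ are bounded below.* We claim that
$$\operatorname{ord}\varphi(h)\ge\mu-Cp^k\qquad\text{for all }h\in\Gamma.\tag{6}$$

By Lemma 5, the $T_nf$ with $n<rp^k$ generate $\Lambda_k$. Since $\mathcal O$ is local, we can choose among them a basis $h_j=T_{n_j}f$, for $1\le j\le r$.

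Induction using (4) shows that $w^n\theta^nf$ is a combination of $f,\dots,\theta^{r-1}f$ with coefficients in $E[t]$ of degree at most $nr\ell$. The same then holds for $w^nT_nf$.

So the determinant of the vectors $w^{n_j}h_j$ in the basis $(\theta^if)_{i<r}$ is a nonzero polynomial of degree at most $r\cdot rp^k\cdot r\ell=Cp^k$. Multiply it by a power of $p$ to obtain $\Delta\in W[t]$ with $\bar\Delta\ne0$.

Cramer's rule gives $\Delta\mathcal M\subset\bigoplus_jR[1/p]\,h_j$. Also $\Delta\Lambda_k\subset\bigoplus_j\mathcal O\,h_j$. Therefore
$$\Delta\Gamma\subset\bigoplus_jR\,h_j .$$
By (3), each $\varphi(h_j)=T_{n_j}y$ has order at least $\mu$. So $\operatorname{ord}(\bar\Delta\,\varphi(h))\ge\mu$ for $h\in\Gamma$. Since $\operatorname{ord}\bar\Delta\le Cp^k$, this proves (6).

Thus $m=\min_{h\in\Gamma}\operatorname{ord}\varphi(h)$ exists, and
$$\mu-m\in\mathbb Z,\qquad 0\le\mu-m\le Cp^k.\tag{7}$$

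*Step 3: the minimum is congruent to an exponent.* The numbers $m$ and $\lambda_i$ lie in $\mathbb Z_{(p)}$. We claim that $m\equiv\lambda_i\pmod{p^{k+1}}$ for some $i$.

Suppose not. For each $i$, choose $j_i\in\{0,\dots,k\}$ such that the $p$-adic digits of $m$ and $\lambda_i$ in position $j_i$ differ. By Lucas's theorem, $\binom\nu{p^j}$ is congruent modulo $p$ to the digit of $\nu$ in position $j$. Hence the polynomial
$$u(X)=\prod_{i=1}^r\left(\binom X{p^{j_i}}-\binom{\lambda_i}{p^{j_i}}\right)$$
takes a unit value at $m$.

The operator $u(\theta)$ preserves $\Lambda_k$, since each $T_{p^{j_i}}$ does. Also $\chi$ divides $u$ in $\mathbb Q[X]$, so $u(\theta)\mathcal M\subset t\mathcal M$ by (5). Since $t$ is a unit of $\mathcal O$, we conclude that
$$t^{-1}u(\theta)\,\Gamma\subset\Gamma .$$
Take $h\in\Gamma$ with $\operatorname{ord}\varphi(h)=m$. By (3), $\varphi(t^{-1}u(\theta)h)$ has order $m-1$. This contradicts the minimality of $m$, and proves the claim.

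*Step 4: the congruence is an equality.* Let $\lambda$ be an exponent with $m\equiv\lambda\pmod{p^{k+1}}$. Then $bD(m-\lambda)$ is an integer divisible by $p^{k+1}$. By (7),
$$bD\,|m-\lambda|\le D\bigl(b|\mu|+bCp^k+bA\bigr)\le c_1D(1+C+A)\,p^{k+1}<p^{k+1}.$$
Hence $m=\lambda$, and (7) gives the result. ∎

Residual solutions arise as follows.

**Lemma 7.** *Suppose that $f$ is integral at $\mathfrak p$ and that $\bar f=f_{\mathfrak p}$ is separable algebraic over $F(x)$. Then every root in $F((t^{1/b}))$ of the minimal polynomial of $\bar f$ is a residual solution.*

*Proof.* Take a relation $\sum u_n\partial^{[n]}f=0$ over $\mathcal O$. After multiplying by a unit, we may assume $u_n\in W[x]$. Reducing in $W[[x]]$ gives $\sum\bar u_n\partial^{[n]}\bar f=0$.

Let $Q(x,Y)$ be the minimal polynomial, and let $y$ be $\bar f$ or one of the roots in question. By Hensel's lemma, $\sum_n(\partial^{[n]}y)z^n$ is the unique root of $Q(x+z,Y)$ congruent to $y$ modulo $z$. So $\partial^{[n]}y$ is a rational expression in $x$ and $y$ that does not depend on the choice of root. The relation therefore holds for every root. ∎

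## 5. Rational reductions and Ruzsa's conjecture

*Proof of Theorem 3(a).* Let $\mathfrak p$ be a good prime at which $f$ is integral and $\bar f$ is rational. Suppose that one of the following holds:

- $\mathfrak p$ is $1$-bounded and $\deg\bar f\le cp^2$;
- $\mathfrak p$ is $k$-bounded for all $k$.

If $\bar f\neq0$, apply Lemma 7 and Proposition 6 with $b=1$ to the expansion of $\bar f$ at each point. In the first case take $k=1$, noting that $|\mu|\le\deg\bar f$. In the second take $k$ large.

It follows that $\bar f$ has poles only in $\bar\Sigma\cup\{\infty\}$, each of order at most $A$. So $\bar q^A\bar f$ is a polynomial of degree at most $B$. This also holds if $\bar f=0$.

Thus $\mathfrak p$ divides the coefficient of $x^n$ in $q^Af$ for every $n>B$. As $f$ is not rational, one of these coefficients is nonzero. So there are only finitely many such $\mathfrak p$. Lemma 4 now gives (a). ∎

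The next corollary answers a question of Delaygue and Rivoal and contains their Conjecture 3 [DR].

**Corollary 8.** *Let $I=\mathbb N$ or $\mathbb Z$. Let $a:I\to\mathbb Z$ satisfy $a(n+p)\equiv a(n)\pmod p$ for all $n\in I$ and all $p$ in a set $\mathcal P$ that is not thin. If $f=\sum_{n\ge0}a(n)x^n$ is a $G$-function, then $a$ is a polynomial.*

*Proof.* For $p\in\mathcal P$,
$$f_p=\frac{\sum_{n=0}^{p-1}a(n)x^n}{(1-x)^p}.$$
This has degree at most $p$, so $f$ is rational by Theorem 3(a).

Write $f=P/Q$ in lowest terms, with $Q$ monic. For large $p$, the reductions of $P$ and $Q$ remain coprime and keep their degrees. Hence $\deg P<\deg Q$, and $Q\equiv(x-1)^{\deg Q}\pmod p$ for infinitely many $p$. So $Q=(x-1)^{\deg Q}$. It follows that $a(n)=H(n)$ for all $n\ge0$, for some $H\in\mathbb Q[X]$.

If $n\in I$ is negative, then $a(n)\equiv a(n+p)=H(n+p)\equiv H(n)\pmod p$ for all large $p\in\mathcal P$. Hence $a(n)=H(n)$. ∎

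It remains to produce the differential equation. This step is due to Perelli and Zannier [PZ]. We include a proof in the generality we need.

**Lemma 9.** *Under the hypotheses of Theorem 1, $\sum_{n\ge0}a(n)x^n$ is a $G$-function.*

*Proof.* Choose $C_0\ge1$ and $1<\rho<e^{\kappa\delta}$ with $|a(n)|\le C_0\rho^{|n|}$ for all $n$. Fix an integer $g\ge2$ such that
$$\gamma:=\Bigl(\frac1\kappa+\frac3{g-1}\Bigr)\log\rho<\delta .$$
Use the enumeration $n_0,n_1,\dots$ of §1.1. Then $\{n_0,\dots,n_s\}$ is an interval with endpoint $n_s$, and $|n_s|\le s/\kappa+1$.

Let $N$ be a large multiple of $g$, and consider
$$z(n)=\sum_{0\le i<g^2}\ \sum_{0\le j<N/g}\xi_{ij}\,n^i\,a(n+j).$$
The conditions $z(n_s)=0$ for $s<N$ are $N$ linear equations in the $gN$ unknowns $\xi_{ij}$. Their coefficients are integers bounded by $C_0N^{g^2}\rho^{2N}$. Siegel's lemma gives a nonzero integer solution with
$$\log\max|\xi_{ij}|\le\frac{2N\log\rho}{g-1}+O(\log N).$$
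Consequently $\log|z(n_s)|\le\gamma s+O(\log s)$ for $s\ge N$. The implied constants do not depend on $N$.

Suppose $z\not\equiv0$, and let $s\ge N$ be least with $z(n_s)\ne0$. For each $p\in\mathcal P$ with $p\le s$, one of $n_s\pm p$ is among $n_0,\dots,n_{s-1}$. Since $z$ has period $p$ modulo $p$, it follows that $p$ divides $z(n_s)$. Hence
$$\sum_{p\in\mathcal P,\ p\le s}\log p\le\gamma s+O(\log s).$$
This is impossible for large $N$, because $\gamma<\delta$.

So $z\equiv0$. This is a nontrivial linear recurrence for $a$ with polynomial coefficients, and it gives a linear differential equation for the generating series. That series has integer coefficients of at most exponential growth, so it is a $G$-function. ∎

*Proof of Theorem 1.* Since $\delta>0$, partial summation shows that $\mathcal P$ is not thin. Apply Lemma 9 and Corollary 8. ∎

## 6. Algebraic reductions

We first record a consequence of (C).

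**Lemma 10.** *Fix an embedding $K\subset\mathbb C$. Suppose that the $G$-function $f$ is a finite sum of nonzero formal Puiseux series $y_j$ over $\mathbb C$, with each $y_j'/y_j$ algebraic over $\mathbb C(x)$. Then $f$ is algebraic.*

*Proof.* Let $M_K$ be the differential module over $K(x)$ generated by $f$. Inside the field of Puiseux series, choose a finite Galois extension $\mathcal E$ of $\mathbb C(x)$ containing all the $y_j'/y_j$.

Then $M_K\otimes\mathbb C(x)$ is a subquotient of the external direct sum $\bigoplus_j\mathcal Ey_j$, viewed as a differential module over $\mathbb C(x)$. After extension of scalars to $\mathcal E$, this sum becomes a direct sum of modules of rank one. So its subquotient $M_K\otimes\mathcal E$ is also a direct sum of modules of rank one.

Such a decomposition is expressed by finitely many algebraic identities and nonvanishing conditions, involving finitely many complex numbers. By the Nullstellensatz, we may specialize these numbers to $\overline{\mathbb Q}$. Thus $M_K$ becomes a direct sum of rank one modules over the function field of a curve defined over a number field.

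If $\mathfrak p$ is $1$-bounded, the identity $\partial^{jp}=(p!)^j(\partial^{[p]})^j$ gives $\partial^{jp}\Lambda(r)\subset p^j\Lambda_1\subset p\Lambda(r)$ for large $j$. By Lemma 4, the $p$-curvature of $M_K$ is therefore nilpotent outside a thin set. So the rank one summands have zero $p$-curvature outside a thin set.

By (C), these summands become trivial over a finite extension. Hence $L$ has a basis of algebraic solutions, and $f$ is algebraic. ∎

*Proof of Theorem 3(b).* Call a good prime *deficient* if $f$ is integral at it, $\bar f$ is nonzero and algebraic of degree $d\le cp$ over $F(x)$, and one of the following holds:

1. $\mathfrak p$ is $1$-bounded, and $\bar f$ is a root of a nonzero $Q(x,Y)$ with $\deg_xQ\le cp^2$;
2. $\mathfrak p$ is $k$-bounded for all $k$.

By Lemma 4, it suffices to show that $f$ is algebraic if there are infinitely many deficient primes.

Fix a deficient prime. Since $d<p$, the element $\bar f$ is separable. Let $\mathcal F$ be the splitting field of its minimal polynomial over $F(x)$, with Galois group $G$. The order of $G$ divides $d!$, so it is prime to $p$. Let $V\subset\mathcal F$ be the $F$-span of the conjugates of $\bar f$.

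At each point $\bar\alpha$, a conjugate $y$ generates an extension of $F((t))$ of some degree $b\le d<p$. This extension is tamely ramified, so it equals $F((t^{1/b}))$. By Lemma 7, $y$ is a residual solution.

We always have $b\le c_1p$. In case 2, Proposition 6 applies to every nonzero residual solution in this field, by taking $k$ large. In case 1, it applies once we check that $b|\mu|\le c_1p^2$.

Put $(A_\alpha,D_\alpha)=(A,D)$ for $\alpha\in\Sigma\cup\{\infty\}$, and $(A_\alpha,D_\alpha)=(0,1)$ otherwise. Then $\sum_\alpha A_\alpha=B$.

*Step 1: poles.* For a conjugate $y$, the integer $b\operatorname{ord}y$ is the order of $\bar f$ at a place of $F(x,\bar f)$. Its absolute value is at most the degree of $\bar f$ as a function on the corresponding curve. In case 1, that degree is at most $\deg_xQ\le c_1p^2$. So Proposition 6 gives $\operatorname{ord}y\ge-A_\alpha$. By linearity,
$$\operatorname{ord}v\ge-A_\alpha\quad\text{for all }v\in V,\text{ at every place above }\bar\alpha.\tag{8}$$
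Here the order is still normalized by $\operatorname{ord}t=1$.

*Step 2: ramification.* We claim that $b$ divides $D_\alpha$.

Suppose not. Let $\sigma$ generate the Galois group of $F((t^{1/b}))/F((t))$, and put $z=y-\sigma^{D_\alpha}y$. This is a nonzero residual solution, and its order $\mu$ satisfies $D_\alpha\mu\notin\mathbb Z$.

Let $y_1,\dots,y_d$ be the conjugates of $\bar f$. The product $\prod_{i\ne j}(y_i-y_j)$ is a nonzero element of $F(x)$, so its orders sum to zero. Choosing one place above each point, we get
$$\sum_{\bar\alpha}\ \sum_{i\ne j}\bigl(\operatorname{ord}_{\bar\alpha}(y_i-y_j)+A_\alpha\bigr)=B\,d(d-1).$$
Every term is nonnegative by (8). At our point, the $b$ distinct pairs $(\sigma^iy,\sigma^{i+D_\alpha}y)$ each contribute $\mu+A_\alpha$. Hence $b\mu\le Bd^2$. Also $-b\mu\le bA\le Bd^2$. So
$$b|\mu|\le Bc^2p^2\le c_1p^2 .$$
Proposition 6 now gives $D_\alpha\mu\in\mathbb Z$, a contradiction.

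Thus $\mathcal F/F(x)$ is unramified outside $\bar\Sigma\cup\{\infty\}$. Taking $\alpha=0$, we may also regard $\mathcal F$ as a subfield of $F((x^{1/D}))$ containing the power series $\bar f$.

*Step 3: the Galois group.* We claim that $\dim_FV\le r$.

Expand $V$ in $F[[t]]$ at a finite point outside $\bar\Sigma$. If $\dim V>r$, choose $v_0,\dots,v_r\in V$ of orders $n_0<\dots<n_r$. The matrix $(\partial^{[n_i]}v_j)$ is triangular and invertible modulo $t$.

On the other hand, $M$ has dimension $r$. So there is a relation $\sum_iu_i\partial^{[n_i]}f=0$ with $u_i\in\mathcal O$ not all divisible by $p$. Each $v_j$ is a residual solution, so the rows of the matrix are linearly dependent. This contradiction proves the claim.

The group $G$ acts faithfully on $V$ and has order prime to $p$, so this representation lifts to characteristic zero. By Jordan's theorem, $G$ has an abelian subgroup $H$ of index at most $J$, where $J$ depends only on $r$. Decomposing $V$ under $H$ gives
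$$\bar f=v_1+\dots+v_r,\tag{9}$$
where each $v_j\in V$ is zero or an eigenvector of $H$.

*Step 4: equations of bounded degree.* If $v_j\ne0$, then $\eta_j=v_j'/v_j$ lies in $\mathcal F^H$. We count its poles as an element of $\mathcal F$.

- Above $\infty$ it has none.
- Above each point of $\bar\Sigma$ it has order at least $-1$. These points contribute at most $\ell|G|$ in total.
- Elsewhere $\mathcal F$ is unramified, so the poles are simple and lie at zeros of $v_j$. By (8), $v_j$ has at most $B|G|$ zeros.

So $\eta_j$ has degree at most $(\ell+B)J$ as an element of $\mathcal F^H$, and $x$ has degree at most $J$. Put $N_0=(\ell+B)J$, which does not depend on $\mathfrak p$. There is then a nonzero polynomial relation between $x$ and $\eta_j$ of degree at most $N_0$ in each variable. Clearing denominators, we write it as
$$\sum_{0\le i,s\le N_0}\gamma_{jis}\,x^i\,(v_j')^s\,v_j^{N_0-s}=0,\tag{10}$$
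where, for each $j$, the $\gamma_{jis}\in F$ are not all zero. Such a relation holds trivially when $v_j=0$. Finally, by (8) and Step 2, $v_j\in x^{-A}F[[x^{1/D}]]$.

*Step 5: passage to characteristic zero.* Suppose there are infinitely many deficient primes. Let $\Omega$ be the ultraproduct of their fields $F$ along a nonprincipal ultrafilter. It is algebraically closed, of characteristic zero and of the cardinality of the continuum, so $\Omega\cong\mathbb C$. Reduction embeds $K$ in $\Omega$.

Take the ultraproduct of the $\gamma_{jis}$, and of the series $v_j$ coefficient by coefficient. This gives series in $x^{-A}\Omega[[x^{1/D}]]$. Each coefficient of (9) and (10) is a polynomial identity in finitely many of these data, of a shape independent of $\mathfrak p$. So both identities hold over $\Omega$, with $f$ in place of $\bar f$. For each $j$, the resulting $\gamma_{jis}$ are still not all zero.

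After discarding zero summands, $f$ is a finite sum of Puiseux series with algebraic logarithmic derivatives. By Lemma 10, $f$ is algebraic. This completes the proof of Theorem 3, and hence of Theorem 2. ∎
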